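# Laver tables and huge cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Qi proved that the function $F$ counting critical points in Laver's algebra of elementary embeddings dominates every provably total computable function of Peano arithmetic. We prove that it dominates every provably total computable function of ZFC, even after adding, for each $n$, the axiom that there is an $n$-huge cardinal. Over Peano arithmetic, the unboundedness of the periods of Laver tables is equivalent to the 1-consistency of this theory. In particular, it is not provable in ZFC, if ZFC is consistent.

## 1. Introduction

The Laver table $A_n$ is the set $\{1,\dots,2^n\}$ with the unique operation satisfying $a*1\equiv a+1\pmod{2^n}$ and the left distributive law
$$a*(b*c)=(a*b)*(a*c).\tag{LD}$$
Its rows are periodic. Let **LP** be the statement that the period of the first row of $A_n$ is unbounded as $n\to\infty$.

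Put $u_0=1$ and $u_{n+1}=1*u_n$. Let $F(n)$ be the largest $r$ such that $u_n$ has value $2^r$ in $A_r$. In primitive recursive arithmetic, LP is equivalent to the totality of $F$. It is also equivalent to the freeness of the algebra generated by $1$ in the inverse limit of the tables [DJ, Theorem 4.4].

The axiom I3 asserts that there is a nontrivial elementary embedding $V_\lambda\to V_\lambda$. Under I3, $F$ is the function studied in [Do, Qi]: it counts the critical points of iterates of the embedding that lie below the $n$th term of its critical sequence.

### Previous results

- Laver, using a theorem of Steel, proved LP from I3 [La]. The observation that $n$-huge cardinals for all $n$ suffice is also attributed to Laver; see [DJ].
- Dougherty proved that $F$ dominates all primitive recursive functions [Do]. Dougherty and Jech deduced that LP is unprovable in primitive recursive arithmetic [DJ].
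- Qi proved that $F$ dominates all provably total computable functions of Peano arithmetic, PA [Qi]. That paper also announces, without proof, a calculation reaching the Buchholz ordinal.

Qi's theorem is the strongest previous lower bound known to me; see also [AI, §5]. Whether LP has any large cardinal strength is listed as open in [CHMT].

### New results

A cardinal $\kappa$ is *$n$-huge* if it is the critical point of an elementary $i:V\to M$ with $M$ closed under sequences of length $i^n(\kappa)$. Let **HUGE** be ZFC together with the axioms "there is an $n$-huge cardinal", one for each $n$. A theory is *1-consistent* if every $\Sigma^0_1$ sentence it proves is true.

**Theorem A.** *Assume LP, which holds for example under I3. Then $F$ eventually dominates every computable function that is provably total in HUGE.*

**Theorem B.** *PA proves that LP is equivalent to the 1-consistency of HUGE.*

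Gödel's second incompleteness theorem gives the following.

**Corollary C.** *If ZFC is consistent, it does not prove LP. If HUGE is consistent, it does not prove LP.*

The new results are Theorem A and the forward implication of Theorem B. The reverse implication is a local form of the Laver–Steel argument, included in Section 8 for completeness. It also shows that in Theorem A the scheme HUGE cannot be replaced by the single axiom "for every $n$ there is an $n$-huge cardinal".

### Method

Under LP, the tables give a monoid of increasing maps of $\mathbb N$ (Section 2). We use it to define a first-order theory $S$ with comprehension, reflection and elementarity axioms (Section 3).

The main step is Theorem 4.2. We attach tuples of natural numbers to the formulas in a proof from $S$, and simulate the axioms by moving these tuples with the monoid. Each step of the simulation lowers a natural number that starts at a value of $F$. This bounds the witnesses of existential theorems of $S$. Sections 5–7 show that these theorems include the $\Sigma^0_1$ consequences of HUGE.

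Section 2 follows [DJ]. Section 4 is a realizability argument, in the general style of [Kr]. Section 5 uses an extensional quotient as in [Fr], and reflection arguments in the tradition of [Re]. Section 6 uses Silver's master condition method. Woodin's method for forcing choice (see [Go, §6.3]) serves a similar purpose, but a simpler forcing is enough here.

## 2. An action on the natural numbers

We use these standard finite facts [DJ, §3; De, Chapter X].

- **(T1)** An operation on $\{1,\dots,N\}$ satisfying (LD) and $a*1\equiv a+1\pmod N$ exists exactly when $N$ is a power of $2$. It is then unique.
- **(T2)** Row $a$ of $A_n$ has period $2^p$ for some $p\le n$, and $a*b=2^n$ exactly when $2^p\mid b$. Row $2^n$ has period $2^n$.
- **(T3)** Reduction modulo $2^n$ is a homomorphism $A_{n+1}\to A_n$. The period of a row is equal to, or twice, the period of its reduction.

**Assume LP in Sections 2–7.**

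Let $\mathcal A$ be the free left distributive algebra on a generator $j$. For $a\in\mathcal A$, let $[a]_n$ be its value in $A_n$ at $j=1$, and let $2^{p_n(a)}$ be the period of that row. Define, at first with values in $\mathbb N\cup\{\infty\}$,
$$\operatorname{crit}(a)=\sup\{n:[a]_n=2^n\},\qquad a(m)=\sup\{n:p_n(a)\le m\}.$$

**Lemma 2.1.** *Each $a\in\mathcal A$ acts as a strictly increasing map $\mathbb N\to\mathbb N$ and fixes every $m<\operatorname{crit}(a)$. Moreover,*
$$\operatorname{crit}(a*b)=a(\operatorname{crit}b),\qquad (a*b)(a(m))=a(b(m)).$$

*Proof.* By (T2) and (T3), $[a*b]_n=2^n$ if and only if $p_n(a)\le\operatorname{crit}(b)$. This gives the first identity. The left power $c=(\cdots(j*j)*\cdots)*j$ with $2^m$ factors has $\operatorname{crit}(c)=m$. Taking critical points in $(a*b)*(a*c)=a*(b*c)$ gives the second identity.

Each map $a$ is nondecreasing and satisfies $a(m)\ge m$. LP says that $j$ has finite values. Since $(a*b)(m)\le(a*b)(a(m))=a(b(m))$, induction on terms shows that every $a$ has finite values. Thus the sequence $p_n(a)$ is unbounded. It starts at $0$ and has increments $0$ or $1$, so $a$ is strictly increasing.

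Finally, if $m<\operatorname{crit}(a)$, then $p_{m+1}(a)=m+1$, so $a(m)=m$. ∎

Let $\mathcal W$ be the monoid of finite words over $\mathcal A$. It acts on $\mathbb N$ by composition, the rightmost letter acting first. The critical point of a word is the least critical point of its letters, or $\infty$ for the empty word.

For $k=a_1\cdots a_r$ and $e\in\mathcal W$, obtain $k*e$ by replacing each letter $b$ of $e$ with $a_1*(a_2*\cdots(a_r*b))$. Induction on lengths gives
$$\begin{aligned}
(kk')*e&=k*(k'*e),&\quad k*(e*f)&=(k*e)*(k*f),\\
(k*e)(k(m))&=k(e(m)),& \operatorname{crit}(k*e)&=k(\operatorname{crit}e).
\end{aligned}\tag{2.1}$$

Put $j_0=j$, $j_{i+1}=j*j_i$, and $\kappa_i=\operatorname{crit}(j_i)=F(i)$. Then $\kappa_{i+1}=j(\kappa_i)$. Since $\kappa_0=0$ and $\kappa_1=1$, the $\kappa_i$ strictly increase. By induction on $i$,
$$j_i(\kappa_m)=\kappa_m\quad(m<i),\qquad j_i(\kappa_m)=\kappa_{m+1}\quad(m\ge i).\tag{2.2}$$

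For a word $k$ we abbreviate
$$k[i]=k(\kappa_i),\qquad k[i_1,\dots,i_v]=(k[i_1],\dots,k[i_v]).$$

**Lemma 2.2 (Shifts).** *Let $k\in\mathcal W$, $i_1<\dots<i_v$, and $0\le d_1\le\dots\le d_v$. There are $e\in\mathcal W$ and a strictly increasing $\sigma:\mathbb N\to\mathbb N$ such that, for all $i$ and all $t\le v$,*
$$\operatorname{crit}(e)\ge k[i_1],\qquad e(k[i])=k[\sigma(i)],\qquad \sigma(i_t)=i_t+d_t,\qquad \sigma(i)\le i+d_v.$$

*Proof.* Take $e=k*\bigl(j_{i_1}^{d_1}j_{i_2}^{d_2-d_1}\cdots j_{i_v}^{d_v-d_{v-1}}\bigr)$, with powers taken in $\mathcal W$. Apply (2.1) and (2.2). ∎

## 3. A structure and a theory

### The structure $U$

Let $U_0$ consist of the formal objects generated by the following table. Here $t,a\in\mathbb N$, $f\in\mathcal W$, and $x,y\in U_0$.

| Object | Height | Image under $k\in\mathcal W$ |
|---|---|---|
| number $\bar t$ | $-1$ | $\bar t$ |
| point $\mathrm{pt}(a)$ | $a$ | $\mathrm{pt}(k(a))$ |
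| map $[f,a]$ | $f(a)$ | $[k*f,k(a)]$ |
| pair $\langle x,y\rangle$ | maximum of the two heights | $\langle kx,ky\rangle$ |

Write $|x|$ for the height, and set $k(-1)=-1$. By (2.1), this is a monoid action, and
$$|kx|=k(|x|),\qquad k(ex)=(k*e)(kx).\tag{3.1}$$

Let $\sim$ be the equivalence relation on maps generated by
$$e[f,a]\sim[f,a]\quad\text{whenever }\operatorname{crit}(e)>f(a).$$
In this situation $e[f,a]=[e*f,a]$. Extend $\sim$ to pairs componentwise, and let it be equality on numbers and points.

The relation $\sim$ preserves heights. The action respects it, by (3.1) and the formula for $\operatorname{crit}(k*e)$. So $\mathcal W$ acts on $U=U_0/{\sim}$, and in $U$,
$$\operatorname{crit}(e)>|x|\quad\Longrightarrow\quad ex=x.\tag{3.2}$$

Give $U$ the following functions and relations, besides equality:

- the injective pairing function;
- $s(\bar t)=\overline{t+1}$, with $s(x)=\bar0$ if $x$ is not a number;
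- $\operatorname{app}([f,a],x)=fx$ if $|x|<a$, with value $\bar0$ in all other cases;
- the relation $x\lhd y$, meaning $|x|<|y|$;
- the graphs $\mathrm{Add}$ and $\mathrm{Mul}$ of addition and multiplication on numbers.

The function $\operatorname{app}$ is well defined. Indeed, if $\operatorname{crit}(e)>f(a)$ and $|x|<a$, then (3.1) and (3.2) give
$$(e*f)x=(e*f)(ex)=e(fx)=fx.$$
Every $k\in\mathcal W$ commutes with the three functions and preserves the relations. For $\operatorname{app}$, this is (3.1).

The *size* $\|x\|$ is the maximum of $|x|$ and all $t$ such that $\bar t$ is $x$ or an iterated component of $x$. Applying one of the three functions increases the maximum size by at most $1$. Also,
$$\|x\|<a\quad\Longrightarrow\quad\|kx\|<k(a).\tag{3.3}$$

### The theory $S$

Add a binary relation symbol $\eta$ to the language of $U$. Formulas may contain elements of $U$ as constants, which we call *parameters*. For a formula $A$, obtain $kA$ by applying $k$ to its parameters.

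We write all formulas in the following form. A formula is either atomic or *negative*, meaning of the form
$$\neg\exists\vec x\,(A_1\wedge\dots\wedge A_r),$$
where the $A_i$ are formulas and $\vec x$ may be empty. Every first-order formula is equivalent to one of these. We identify formulas that differ only in the names of bound variables.

The *width* $w(A)$ is $0$ if $A$ is atomic. For the displayed formula it is $2+\sum_i w(A_i)$.

For a parameter-free formula $\varphi(x)$ and a tuple $\vec a\in\mathbb N^{w(\varphi)}$, let $\operatorname{code}(\varphi,\vec a)\in U$ be the list, formed by iterated pairing, of the Gödel number of $\varphi$ and the points $\mathrm{pt}(a_i)$. It determines $\varphi$ and $\vec a$, and $k\operatorname{code}(\varphi,\vec a)=\operatorname{code}(\varphi,k\vec a)$. Put
$$c_i=\mathrm{pt}(\kappa_i),\qquad g_n=[j,\kappa_n],\qquad b_\varphi=\operatorname{code}\bigl(\varphi,(\kappa_0,\dots,\kappa_{w(\varphi)-1})\bigr).$$
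We write $g_n(x)$ for $\operatorname{app}(g_n,x)$.

A *clause* is the universal closure of $P_1\wedge\dots\wedge P_r\to Q_1\vee\dots\vee Q_v$, with all $P_i,Q_i$ atomic. The theory $S$ has the following axioms, where $\varphi$ ranges over **parameter-free** formulas, which may contain $\eta$.

- **(S1)** The equality axiom $x=x'\wedge y=y'\wedge x\mathrel\eta y\to x'\mathrel\eta y'$, and every $\eta$-free clause $B$ such that $U\models kB$ for all $k\in\mathcal W$.
- **(S2)** $\forall x\lhd c_0\,\bigl(x\mathrel\eta b_\varphi\leftrightarrow\varphi(x)\bigr)$.
- **(S3)** $\forall\vec x\lhd c_0\,\bigl(\exists y\,\varphi(\vec x,y)\to\exists y\lhd c_0\,\varphi(\vec x,y)\bigr)$.
- **(S4)** $\forall\vec x\lhd c_n\,\bigl(\varphi(\vec x)\to\varphi(g_n(\vec x))\bigr)$, for each $n$.

Scheme (S1) includes the other equality axioms. It implies that $\lhd$ is transitive, that pairing is injective, and that $\mathrm{Add}$ and $\mathrm{Mul}$ satisfy their recursion clauses. It also gives
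$$\begin{gathered}
\langle x,y\rangle\lhd z\leftrightarrow(x\lhd z\wedge y\lhd z),\qquad z\lhd\langle x,y\rangle\leftrightarrow(z\lhd x\vee z\lhd y),\\
\bar0\lhd c_0,\qquad s(x)\lhd c_0,\qquad c_i\lhd c_{i+1},\\
g_n(c_i)=c_{i+1}\quad(i<n),\qquad x\lhd c_0\to g_n(x)=x.
\end{gathered}$$
For the last clause, use (3.2) and $\operatorname{crit}(k*j)=k[0]$.

## 4. Bounding witnesses

### Derivations

A *goal* is a finite list $\Delta(\vec y)$ of $\eta$-free atomic formulas whose parameters are numbers. The following lists are *closing*. Here $t,\vec t$ are arbitrary terms and $\varphi$ is parameter-free.

- **(L0)** $\neg\exists\vec x\bigwedge_i A_i(\vec x)$, together with all the $A_i(\vec t\,)$.
- **(L1)** $P_1,\dots,P_r,\neg Q_1,\dots,\neg Q_v$, for a substitution instance of a clause in (S1).
- **(L2a)** $t\mathrel\eta b_\varphi$, $\ \neg\varphi(t)$.
- **(L2b)** $t\lhd c_0$, $\ \varphi(t)$, $\ \neg(t\mathrel\eta b_\varphi)$.
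- **(L3)** $\vec t\lhd c_0$, $\ \varphi(\vec t,t)$, $\ \neg\exists y\,(y\lhd c_0\wedge\varphi(\vec t,y))$.
- **(L4)** $\vec t\lhd c_n$, $\ \varphi(\vec t\,)$, $\ \neg\varphi(g_n(\vec t\,))$.
- **(L5)** $\Delta(\vec t\,)$, if a goal has been specified.

A *derivation of $\Gamma$* is a finite binary tree whose nodes $\nu$ carry finite sets $\Gamma_\nu$ of formulas, with $\Gamma$ at the root. Each leaf contains a specified closing list, whose terms count as part of the derivation. Each inner node has a *cut formula* $A=\neg\exists\vec x\,(A_1\wedge\dots\wedge A_r)$, with $\vec x$ not free in $\Gamma_\nu$. Its left and right children carry
$$\Gamma_{\nu0}=\Gamma_\nu\cup\{A_1,\dots,A_r\},\qquad \Gamma_{\nu1}=\Gamma_\nu\cup\{A\}.$$

**Lemma 4.1.** *If a finite set $\Gamma$ is unsatisfiable in models of $S$, it has a derivation without a goal. If $S\vdash\exists\vec y\bigwedge\Delta$, then $\varnothing$ has a derivation with goal $\Delta$.*

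*Proof.* Start with a finite set having no derivation, and enumerate all negative formulas. At each stage we can preserve underivability by adding either the next formula $A$, or its components $A_i$ at fresh variables. Let $H$ be the union of these sets. It contains no closing list.

In the term structure, declare an atom true exactly when it belongs to $H$. By induction, the same equivalence holds for every formula. A negative formula in $H$ is true because $H$ avoids (L0). A negative formula outside $H$ is false by construction.

Since $H$ avoids the other closing lists, the quotient by equality is a model of $S$. It satisfies the initial set, and the goal, if there is one, has no solution in it. ∎

**Theorem 4.2.** *Suppose $\varnothing$ has a derivation with goal $\Delta$ and with $d$ nodes. Let $w\ge2$ bound the widths of its formulas. Let $l\ge w$ bound the depths of its terms, and suppose all its parameters have size less than $\kappa_l$. Then $\Delta$ has a solution in $U$ whose entries have size less than*
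$$F\bigl((4w)^d\,l\bigr).$$

The proof occupies the rest of this section. Fix the derivation.

### Indices and states

Assign integers $l_\nu<h_\nu$ to the nodes, starting with $l_{\rm root}=l$. At a leaf put $h_\nu=2wl_\nu+1$. At an inner node put, in this order,
$$l_{\nu0}=l_\nu+w,\qquad l_{\nu1}=h_{\nu0}+1,\qquad h_\nu=h_{\nu1}+1.$$
If the subtree at $\nu$ has $d_\nu$ nodes, induction gives
$$h_\nu\le(4w)^{d_\nu}l_\nu.\tag{4.1}$$
For an inner node whose cut formula has width $v$, define the increasing $v$-tuple
$$\pi_\nu=(l_\nu,\ l_\nu+1,\ \dots,\ l_\nu+v-2,\ h_{\nu0}).$$

We will define a relation $\vec a\Vdash A$ between sentences $A$ and tuples $\vec a\in\mathbb N^{w(A)}$. In this relation, closed terms are identified with their values in $U$. This identification is compatible with substitution and with the action of $\mathcal W$.

We first introduce terminology that refers to $\Vdash$.

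- A sentence $A$ is *$(k,n)$-available* if $k[\vec\imath\,]\Vdash A$ for some strictly increasing tuple $\vec\imath$ of indices less than $n$. For an atom this means $()\Vdash A$.
- Let $\rho$ assign elements of $U$ to the variables of the derivation. The sentence $B^{k,\rho}$ is obtained from $kB$ by substituting the values of $\rho$ for the free variables.
- A *state at $\nu$* is a pair $(k,\rho)$ such that all values of $\rho$ have size less than $k[l_\nu]$, and $B^{k,\rho}$ is $(k,l_\nu)$-available for every $B\in\Gamma_\nu$. Its *top* is the natural number $k[h_\nu]$.

Let $\Vdash$ be the least relation closed under these rules.

1. If $A$ is an $\eta$-free atomic sentence true in $U$, then $()\Vdash A$.
2. If $\varphi(x)$ is parameter-free and $\vec a\Vdash\varphi(u)$, then $()\Vdash u\mathrel\eta\operatorname{code}(\varphi,\vec a)$.
3. If $(k,\rho)$ is a state at an inner node $\nu$ with cut formula $A$, then $k[\pi_\nu]\Vdash A^{k,\rho}$.

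Each rule uses finitely many instances of $\Vdash$, all positively, so this is an ordinary inductive definition. The form of a sentence determines which rule can produce it.

**Lemma 4.3.** *Suppose $\vec a\Vdash A$ and $e\in\mathcal W$.*

*(a) $e\vec a\Vdash eA$.*

*(b) If $A$ is negative and $\operatorname{crit}(e)\ge a_1$, then $eA=A$.*

*Proof.* For (a), use induction on the generation of $\Vdash$. Rules 1 and 2 are preserved by the action. For rule 3, note that $e(B^{k,\rho})=B^{ek,e\rho}$. By (3.3) and the induction hypothesis, $(ek,e\rho)$ is again a state at $\nu$.

For (b), the assertion $\vec a\Vdash A$ comes from rule 3, with $a_1=k[l_\nu]$. The values of $\rho$, and the images under $k$ of the parameters of the derivation, all have height less than $k[l_\nu]$. Apply (3.2). ∎

**Lemma 4.4.** *Let $A=\neg\exists\vec x\,(A_1(\vec x)\wedge\dots\wedge A_r(\vec x))$ be a sentence of width $v$. Suppose that $A,A_1(\vec u),\dots,A_r(\vec u)$ are $(k,n)$-available, and that the entries of $\vec u$ have size less than $k[n]$. Then there is a state with top $k[vn]$.*

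*Proof.* We first show that an available sentence can be moved. Suppose that $k[i_1,\dots,i_p]\Vdash B$, where $p>0$ and $i_1<\dots<i_p<n$. For any $q\ge0$, the differences $(q+t)n-i_t$ are positive and increase with $t$. Lemmas 2.2 and 4.3 therefore give
$$k[(q+1)n,\dots,(q+p)n]\Vdash B.$$
The sentence $B$ is unchanged because the shift has critical point at least $k[i_1]$.

Apply this separately to $A$ and to each negative $A_i(\vec u)$. We obtain
$$k[n,2n,\dots,vn]\Vdash A,\qquad \vec a_i\Vdash A_i(\vec u),$$
where $\vec a_1,\dots,\vec a_r$ are the consecutive blocks of $k[2n,\dots,(v-1)n]$ of lengths $w(A_1),\dots,w(A_r)$. Atoms receive empty blocks.

The assertion about $A$ must come from rule 3. So there is a state $(k',\rho')$ at an inner node $\mu$, with cut formula $C=\neg\exists\vec x\bigwedge_i C_i$, such that
$$C^{k',\rho'}=A,\qquad k'[\pi_\mu]=k[n,2n,\dots,vn].$$
Let $\rho''$ agree with $\rho'$ except that it sends $\vec x$ to $\vec u$. We claim that $(k',\rho'')$ is a state at $\mu0$.

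The new values have size less than $k[n]=k'[l_\mu]$. The formulas of $\Gamma_\mu$ are unaffected, since $\vec x$ is not free in them. Finally, $C_i^{k',\rho''}=A_i(\vec u)$, and $\vec a_i$ is a block of $k'[l_\mu+1,\dots,l_\mu+v-2]$. So this sentence is $(k',l_{\mu0})$-available.

The top of this state is $k'[h_{\mu0}]=k[vn]$. ∎

### Proof of Theorem 4.2

The empty word and the constant assignment $\bar0$ form a state at the root, with top $F(h_{\rm root})$. Among all states at all nodes, choose one with least top, say $(k,\rho)$ at $\nu$.

If $\nu$ were an inner node, rule 3 would make $(k,\rho)$ a state at $\nu1$, with smaller top. So $\nu$ is a leaf.

Put $n=l_\nu$. Every term of the derivation has depth at most $n$. Its value under $(k,\rho)$ therefore has size less than $k[n]+n\le k[2n]$.

We show that the leaf is of type (L5). In every other case we verify the hypotheses of Lemma 4.4, with $2n$ in place of $n$ and with a sentence of width at most $w$. This gives a state with top at most $k[2wn]<k[h_\nu]$, contrary to minimality. Below, $u$ and $\vec u$ are the values of $t$ and $\vec t$.

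**(L0).** The hypotheses hold directly.

**(L1).** All the atoms $P_i^{k,\rho}$ are available. If the clause is $\eta$-free, they are true in $U$. Then some $Q_i^{k,\rho}$ is true, and hence available. For the equality axiom for $\eta$, the conclusion is the same sentence as the last premise. In either case an atom and its negation are both available.

**(L2a).** We have $()\Vdash u\mathrel\eta kb_\varphi$. This comes from rule 2, so
$$k[0,\dots,w(\varphi)-1]\Vdash\varphi(u).$$
Since $w(\varphi)\le n$, both $\varphi(u)$ and its negation are $(k,n)$-available.

**(L2b).** Here $|u|<k[0]$, and $k[\vec\imath\,]\Vdash\varphi(u)$ for an increasing tuple $\vec\imath$ below $n$. By rule 2,
$$()\Vdash u\mathrel\eta b,\qquad\text{where } b=\operatorname{code}(\varphi,k[\vec\imath\,]).$$
Apply Lemma 2.2 to send the indices $(0,\dots,w(\varphi)-1)$ to $\vec\imath$. If $w(\varphi)=0$, use the empty word. The resulting $e$ has critical point at least $k[0]$, so it fixes $u$. It sends $kb_\varphi$ to $b$, and it increases indices by at most $n$.

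Apply Lemma 4.3(a) to the available sentence $\neg(u\mathrel\eta kb_\varphi)$. This shows that $\neg(u\mathrel\eta b)$ is $(k,2n)$-available. So again an atom and its negation are both available.

**(L3).** The entries of $\vec u$ have height less than $k[0]$. Let $e=k*j^n$. It fixes $\vec u$ and sends every $k[i]$ to $k[i+n]$. Since $\varphi$ is parameter-free, Lemma 4.3(a) shows that
$$\neg\exists y\,\bigl(y\lhd\mathrm{pt}(k[n])\wedge\varphi(\vec u,y)\bigr)$$
is $(k,2n)$-available.

The functions of $U$ do not increase maximum height, so $|u|<k[n]$. Thus $u\lhd\mathrm{pt}(k[n])$ is available by rule 1. The sentence $\varphi(\vec u,u)$ is available by assumption.

**(L4).** The entries of $\vec u$ have height below the image under $k$ of the point $c_m$ in this list. Let $e=k*j$. Since $kg_m=[e,k[m]]$, the terms $g_m(\vec t\,)$ have values $e\vec u$. Thus $\neg\varphi(e\vec u)$ is available by assumption. By Lemma 4.3(a), $\varphi(e\vec u)$ is $(k,n+1)$-available.

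So the leaf is of type (L5). The parameters of $\Delta$ are numbers, which $k$ fixes. Hence $\Delta(\vec u)$ is true in $U$. The entries of $\vec u$ have size less than
$$k[2n]<k[h_\nu]\le F(h_{\rm root}),$$
and (4.1) completes the proof. ∎

## 5. Interpreting set theory

In ZF, call a limit ordinal $\delta>\omega$ *inaccessible* if every function $V_\xi\to\delta$ with $\xi<\delta$ has bounded range. Then $V_\delta\models\mathrm{ZF}$. Let $E_n$ be the following statement.

> There are inaccessible $\lambda_0<\dots<\lambda_{n+1}$ and an elementary $J:V_{\lambda_n}\to V_{\lambda_{n+1}}$ such that $J$ is the identity on $V_{\lambda_0}$ and $J(\lambda_i)=\lambda_{i+1}$ for $i<n$.

**Proposition 5.1.** *$S$ interprets $\mathrm{ZF}+\{E_n:n\ge1\}$.*

*Proof.* Let $M\models S$. "Definable" will mean definable in $M$ with parameters. Put $M_i=\{x:x\lhd c_i\}$.

By (S3) and the Tarski–Vaught test, $M_0\preceq M$ in the language without parameters. Each instance of (S3) is a property of $c_0$, and (S4) transfers it successively to each $c_i$. Thus $M_i\preceq M$ for all $i$.

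Any finitely many elements of $M_0$ have a strict $\lhd$-upper bound in $M$. By elementarity, so do any finitely many elements of $M$.

**Separation.** Define
$$x\mathrel\varepsilon z\iff\exists b,p\,\bigl(z=\langle b,p\rangle\wedge x\lhd p\wedge\langle x,p\rangle\mathrel\eta b\bigr).$$
Then $x\mathrel\varepsilon z$ implies $x\lhd z$. We claim that, for every parameter-free $\psi$,
$$\forall a,u\ \exists z\ \forall x\ \bigl(x\mathrel\varepsilon z\leftrightarrow x\lhd a\wedge\psi(x,u)\bigr).\tag{5.1}$$
Since $M_0\preceq M$, it is enough to check this for $a,u\in M_0$. Let $\varphi(v)$ say that $v=\langle x,\langle a',u'\rangle\rangle$ for some $x,a',u'$ with $x\lhd a'$ and $\psi(x,u')$. By (S2), $z=\langle b_\varphi,\langle a,u\rangle\rangle$ works. Pairing extends (5.1) to any finite number of parameters.

**Extensionality.** Call a relation $R$ a *bisimulation* if, whenever $xRy$, every $x'\mathrel\varepsilon x$ has some $y'\mathrel\varepsilon y$ with $x'Ry'$, and every $y'\mathrel\varepsilon y$ has some $x'\mathrel\varepsilon x$ with $x'Ry'$. Put $x\approx y$ if, for some $z$, the relation $\{(u,v):\langle u,v\rangle\mathrel\varepsilon z\}$ is a bisimulation containing $(x,y)$.

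The relation $\approx$ is a definable bisimulation. It contains every definable bisimulation $R$, because the restriction of $R$ to $\{x:x\lhd a\}$ is a bisimulation and is coded by some $z$, by (5.1). It follows that $\approx$ is an equivalence relation. It also follows that $x\approx y$ holds exactly when $x$ and $y$ have the same $\varepsilon$-members up to $\approx$.

Let $Q=M/{\approx}$, with $[x]\in[y]$ if $x\approx x'\mathrel\varepsilon y$ for some $x'$. Then $Q$ is extensional. By (5.1),
$$\{[x]:x\in C,\ x\lhd a\}\text{ is a set of }Q\text{, for every }a\text{ and every definable }C.\tag{5.2}$$
This gives Pairing and Union. It also gives Separation, even for properties definable in $M$.

**The remaining axioms.** Each $Q_i=\{[x]:x\in M_i\}$ is a transitive set of $Q$, and $Q_i\preceq Q$. The set $Q_0$ witnesses Infinity. It also witnesses each instance of Collection with parameters in $Q_0$, so Collection holds by elementarity.

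For Power Set it is again enough to consider $[a]$ with $a\in M_0$. We show that every subset of $[a]$ belongs to $Q_0$.

Otherwise, since $a,c_0\in M_1\preceq M$, there is $y\in M_1$ with $[y]\subseteq[a]$ and $[y]\notin Q_0$. By (S4),
$$[g_2(y)]\subseteq[a],\qquad [g_2(y)]\notin Q_1.$$
But $g_2$ fixes every $x\mathrel\varepsilon a$. So (S4) also shows that $[y]$ and $[g_2(y)]$ have the same members. Hence $[g_2(y)]=[y]\in Q_1$, a contradiction.

Thus $Q$ satisfies ZF without Foundation. Its cumulative hierarchy $V$ satisfies ZF.

**The embeddings.** Let $\lambda_i$ be the set of ordinals in $Q_i$. Transitivity and elementarity give $V\cap Q_i=V_{\lambda_i}$.

By (S4), $J([x])=[g_{n+1}(x)]$ is a well-defined elementary map $Q_{n+1}\to Q$. It fixes $Q_0$ pointwise. Since $\lambda_i$ is uniformly definable from $c_i$, we have $\lambda_i\in Q_{i+1}$, and $J(\lambda_i)=\lambda_{i+1}$ for $i\le n$.

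The restriction of $J$ to $V_{\lambda_n}$ is a definable subset of $V_{\lambda_n}\times V_{\lambda_{n+1}}$. By (5.2), it is a set of $V$. It is elementary in the sense of $V$, because satisfaction is expressed by a single formula, and $J$ fixes codes of formulas and acts coordinatewise on finite sequences.

Finally, let $f:V_\xi\to\lambda_0$ with $\xi<\lambda_0$. Then $J(f)=f$. If $f$ were unbounded in $\lambda_0$, it would also be unbounded in $\lambda_1$, which is absurd. So $\lambda_0$ is inaccessible. By elementarity, so is every $\lambda_i$. ∎

## 6. Obtaining the axiom of choice

**Proposition 6.1.** *For $m\ge1$, the theory $\mathrm{ZF}+E_{m+3}$ proves every arithmetical theorem of ZFC + "there is an $m$-huge cardinal".*

*Proof.* Put $n=m+3$, and take $J,\lambda_0,\dots,\lambda_{n+1}$ as in $E_n$. We show that some forcing extension contains a transitive model of ZFC with an $m$-huge cardinal. This suffices, since arithmetical sentences are absolute.

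**The forcing.** A set of ordinals is *Easton* if its intersection with each inaccessible $\delta$ is bounded in $\delta$. We use the Easton support iteration that chooses, at each stage $\xi$, a ground model subset of $\xi$.

Explicitly, a condition $p\in\mathbb P_\alpha$ is a function whose domain is an Easton subset of $\alpha$, with the following properties for each $\xi\in\operatorname{dom}p$.

- $p{\restriction}\xi\in\mathbb P_\xi$ and $p(\xi)\subseteq\mathbb P_\xi\times\mathcal P(\xi)$. We regard $p(\xi)$ as a name for the set of $x$ such that $(r,x)\in p(\xi)$ for some $r$ in the generic filter.
- $p{\restriction}\xi$ forces that this set has at most one element.

Put $p'\le p$ if $\operatorname{dom}p\subseteq\operatorname{dom}p'$ and $p'{\restriction}\xi$ forces $p(\xi)\subseteq p'(\xi)$ for each $\xi\in\operatorname{dom}p$.

If $r\in\mathbb P_\xi$ and $r\le p{\restriction}\xi$, then $r\cup p{\restriction}[\xi,\alpha)$ extends both $r$ and $p$. So generic filters restrict to generic filters. For inaccessible $\delta$ we have $\mathbb P_\delta\subseteq V_\delta$. The definition is uniform, so $J(\mathbb P_{\lambda_i})=\mathbb P_{\lambda_{i+1}}$ for $i<n$.

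**A master condition.** Define a function $q$ with domain contained in $[\lambda_1,\lambda_n)$. For $1\le i<n$ and $\lambda_i\le\xi<\lambda_{i+1}$, put $\xi\in\operatorname{dom}q$ if $\xi\in\operatorname{dom}Jp$ for some $p\in\mathbb P_{\lambda_i}$.

Let $q(\xi)$ consist of all $(r,x)\in\mathbb P_\xi\times\mathcal P(\xi)$ such that, for some such $p$, we have $r\le p$ and $r$ forces $\check x\in(Jp)(\xi)$. Thus $q(\xi)$ names the union of the sets $(Jp)(\xi)$ for $p$ in the generic filter on $\mathbb P_{\lambda_i}$.

The domain of $q$ is Easton. Indeed, for inaccessible $\delta\in(\lambda_i,\lambda_{i+1}]$, the function $p\mapsto\sup(\delta\cap\operatorname{dom}Jp)$ on $\mathbb P_{\lambda_i}\subseteq V_{\lambda_i}$ is bounded in $\delta$.

We prove by induction that, for $i<n$ and $\lambda_i\le\xi\le\lambda_{i+1}$, we have $q{\restriction}\xi\in\mathbb P_\xi$ and
$$r\in\mathbb P_\xi,\quad r\le q{\restriction}\xi\quad\Longrightarrow\quad r\le J(r{\restriction}\lambda_i){\restriction}\xi.\tag{6.1}$$

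For $i=0$ this holds because $J$ fixes $\mathbb P_{\lambda_0}$ pointwise. For $i>0$, the case $\xi=\lambda_i$ follows from the preceding interval, since $(Jr){\restriction}\lambda_i=J(r{\restriction}\lambda_{i-1})$. Limit steps follow from the coordinatewise definitions.

Consider the step from $\xi$ to $\xi+1$. Suppose $r\le q{\restriction}\xi$ extends $p_1,p_2\in\mathbb P_{\lambda_i}$ and forces $\check x_t\in(Jp_t)(\xi)$ for $t=1,2$. Put $p=r{\restriction}\lambda_i$. Then $Jp\le Jp_1,Jp_2$, and (6.1) gives $r\le(Jp){\restriction}\xi$. Hence $r$ forces both $x_1$ and $x_2$ into $(Jp)(\xi)$, so $x_1=x_2$. This shows that $q{\restriction}(\xi+1)$ is a condition.

Now let $r\le q{\restriction}(\xi+1)$ and $p=r{\restriction}\lambda_i$. If $\xi\in\operatorname{dom}Jp$, then $r{\restriction}\xi$ forces $(Jp)(\xi)\subseteq q(\xi)\subseteq r(\xi)$. This completes the induction.

Let $G\subseteq\mathbb P_{\lambda_n}$ be generic with $q\in G$, and put $G'=G\cap\mathbb P_{\lambda_{n-1}}$. For $p\in G'$, choose $r\in G$ below $p$ and $q$. By (6.1), $r\le Jp$. Thus $J[G']\subseteq G$.

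The usual lifting argument uses only the forcing theorem, so it is valid in ZF. It extends $J$ to an elementary embedding
$$J:V_{\lambda_n}[G']\to V_{\lambda_{n+1}}[G],\qquad J(G')=G.$$

**An inner model.** Let $X_\xi$ be the subset of $\xi$ chosen by $G$, or $\varnothing$ if none is chosen. By density, every bounded ground model subset of $\lambda_n$ is some $X_\xi$. Put
$$Z=\{(\xi,\zeta):\zeta\in X_\xi\},\qquad K_i=L_{\lambda_i}[Z]\quad(i\le n).$$
We regard $K_i$ as a structure with a predicate for $Z$. Then $J(K_i)=K_{i+1}$ for $i<n$.

Induction on $\xi<\lambda_0$ shows that $J$ fixes $L_\xi[Z]$ pointwise. Hence $K_0\preceq K_1$. Applying $J$ repeatedly gives $K_0\preceq K_1\preceq\dots\preceq K_n$.

These structures satisfy ZFC in the expanded language. Separation and Collection follow from $K_0\preceq K_1$, since $K_0$ and its definable subsets belong to $K_1$. For Power Set, let $a\in K_0$ and $y\in K_1$ with $y\subseteq a$. Then $Jy=y\in J(K_0)$, so $y\in K_0$. Thus the power set of $a$ exists in $K_1$, and hence in $K_0$. The canonical well-order gives Choice. The other axioms hold at every limit level above $\omega$.

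Put $K=K_n$. By transitivity and elementarity, $K_i=V_{\lambda_i}^K$ for $i<n$. Let $h:\lambda_n\to K$ enumerate the canonical well-order. It is definable over $K$, and $h{\restriction}\lambda_i$ enumerates $K_i$. Also $J(h(\xi))=h(J\xi)$ for $\xi<\lambda_{n-1}$.

The ground model set $J[\lambda_{n-2}]$ is some $X_\xi$, so it belongs to $K$. Its increasing enumeration is $J{\restriction}\lambda_{n-2}$. Using $h$, we obtain $J{\restriction}K_{n-2}\in K$.

Since $m<n-2$, we can therefore form in $K$ the ultrafilter
$$\{Y\subseteq\mathcal P(\lambda_m):J[\lambda_m]\in J(Y)\}.$$
It is $\lambda_0$-complete, fine and normal. For each $i<m$ it contains $\{x:\operatorname{ot}(x\cap\lambda_{i+1})=\lambda_i\}$. The existence of such an ultrafilter is the standard characterization of the $m$-hugeness of $\lambda_0$ [Ka, Theorem 24.8]. ∎

## 7. Proofs of the lower bounds

The Matiyasevich theorem is provable in PA [HP]. So every $\Sigma^0_1$ formula is provably equivalent to one of the form $\exists\vec y\,D$, where $D$ is a conjunction of atoms using only $=,\bar0,s,\mathrm{Add},\mathrm{Mul}$. Include $\mathrm{Add}(v,\bar0,v)$ in $D$ for each variable $v$. Then every solution of $D$ in $U$ consists of numbers.

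Let $M\models S$, and let $V$ be the model constructed in Section 5. By (5.2), induction on $\omega^V$ holds for all properties definable in $M$. By (5.1), all definable relations on $M_0$ are coded in $M$. The usual proof of the recursion theorem therefore gives a definable map $\iota:\omega^V\to M_0$ with
$$\iota(0)=\bar0,\qquad\iota(a+1)=s(\iota(a)).$$
By induction and the recursion clauses in (S1), $\iota$ preserves $\mathrm{Add}$ and $\mathrm{Mul}$. Thus it sends solutions of $D$ in $\omega^V$ to solutions in $M$.

Let $N(x)$ be the formula defining the range of $\iota$. It does not depend on $M$. The theory $S$ proves $N(\bar0)$ and $\forall x\,(N(x)\to N(sx))$.

By Propositions 5.1 and 6.1, $\omega^V$ satisfies every arithmetical theorem of HUGE.

### Proof of the forward implication of Theorem B

Suppose HUGE proves the $\Sigma^0_1$ sentence $\exists\vec y\,D$. By the preceding remarks, $D$ has a solution in every model of $S$. Lemma 4.1 and Theorem 4.2 give a solution in $U$. Hence the sentence is true.

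This argument takes place in $\mathrm{ACA}_0+\mathrm{LP}$. The objects $\mathcal A,\mathcal W,U,S$ are countable and arithmetically definable, with quotients represented by least codes. The relation $\Vdash$ is arithmetical, because it asserts the existence of a finite tree of applications of rules 1–3. The inductions and the choice of a least top are therefore arithmetical. Sections 5 and 6 are ordinary interpretation and forcing arguments about formal theories. The completeness theorem for countable theories is available in $\mathrm{ACA}_0$.

Since $\mathrm{ACA}_0$ is conservative over PA for arithmetical sentences [Si], PA proves the implication. ∎

### Proof of Theorem A

Let $f$ be provably total in HUGE. Then so is
$$f^*(t)=\max\{f(x):x\le2^{2^{t+1}}\}.$$
Write its graph as $\exists\vec z\,D(x,y,\vec z)$, with $D$ as above. Then
$$S\vdash\forall x\,\bigl(N(x)\to\exists y\vec z\,D(x,y,\vec z)\bigr).$$
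By Lemma 4.1, fix derivations without a goal of the three sets
$$\{N(x),\neg N(sx)\},\qquad\{N(x),\neg\exists y\vec z\,D(x,y,\vec z)\},\qquad\{\neg N(\bar0)\}.$$
They remain derivations when sentences are added to every node.

For each $t$, construct a derivation of $\varnothing$ with goal $D(s^t\bar0,y,\vec z)$ as follows.

1. Cut on $B_1=\neg\exists x\,(N(x)\wedge\neg N(sx))$, and then on $B_2=\neg\exists x\,(N(x)\wedge\neg\exists y\vec z\,D)$. Close the left children with the first two fixed derivations, and continue to the right.
2. Cut successively on $\neg N(\bar0),\neg N(s\bar0),\dots,\neg N(s^t\bar0)$, continuing to the left. Close the first right child with the third fixed derivation. The other right children are (L0) leaves, by $B_1$.
3. Cut on $\neg\exists y\vec z\,D(s^t\bar0,y,\vec z)$. The left child is an (L5) leaf. The right child is an (L0) leaf, by $B_2$.

This derivation has $O(t+1)$ nodes, and its terms have depth $O(t+1)$. Its widths and parameters do not depend on $t$. Theorem 4.2 gives a constant $C$ such that
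$$f^*(t)<F(C^{t+1})\qquad\text{for all }t.$$

For large $x$, choose $t$ with $2^{2^t}\le x<2^{2^{t+1}}$. Then $C^{t+1}\le x$. Since $F$ is increasing,
$$f(x)\le f^*(t)<F(C^{t+1})\le F(x).\qquad∎$$

## 8. The reverse implication

We no longer assume LP. The following argument adapts those of Laver and Steel [La, St].

**Proposition 8.1 (ZFC).** *For every $t$, if there is a $(t+1)$-huge cardinal, then $F(t)$ is defined.*

*Proof.* Let $\theta$ be inaccessible. A *representation at $\theta$* is an elementary $i:V_\theta\to N$, where $N$ is a transitive set and $V_\theta\subseteq N$. Its *trace* is
$$\{(y,x)\in V_\theta\times V_\theta:y\in i(x)\}.$$
Let $\mathcal E$ be the set of traces. The trace $I$ of the identity is the membership relation. For $R\in\mathcal E$, let $o(R)$ be the least ordinal height of the target of a representation with trace $R$.

For arbitrary $R,X\subseteq V_\theta$, put
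$$R*X=\{y\in V_\theta:(y,X\cap V_{\operatorname{rank}(y)+1})\in R\}.$$
This operation commutes with truncation to $V_\beta$ for limit $\beta$. Also $I*X=X$.

Let $i:V_\theta\to N$ have trace $R\ne I$. There is a limit $\beta<\theta$ with $i(\beta)>\theta$. Otherwise the supremum $\lambda$ of the critical sequence of $i$ would be below $\theta$. Then $i$ would restrict to a nontrivial elementary map $V_{\lambda+2}\to V_{\lambda+2}$, contrary to Kunen's theorem [Ka, §23]. For any such $\beta$,
$$R*X=i(X\cap V_\beta)\cap V_\theta.\tag{8.1}$$
Elementarity and truncation now give $R*(X*Y)=(R*X)*(R*Y)$.

Let $R'\in\mathcal E$. For every inaccessible $\delta<\beta$, the set $R'\cap V_\delta$ is the trace of a representation at $\delta$ that belongs to $V_\theta$. To obtain one, restrict a representation of $R'$ to $V_\delta$. Then collapse an elementary submodel of its target that has size $\delta$ and includes both $V_\delta$ and the range.

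Apply $i$ to this assertion about $R'\cap V_\beta$, and take $\delta=\theta$ in $N$. By (8.1), $R*R'$ has a representation belonging to $N$. Thus $\mathcal E$ is a left distributive algebra, and
$$R\ne I\quad\Longrightarrow\quad o(R*R')<o(R).$$

Consequently, the left powers $R_1=R$, $R_{a+1}=R_a*R$ reach $I$. Let $d$ be least with $R_d=I$. The elements $R_1,\dots,R_d$ are distinct. We have
$$R_a*R_{b+1}=(R_a*R_b)*R_{a+1}.$$
Descending induction on $a<d$, with an inner induction on $b$, shows that $R_a*R_b\in\{R_{a+1},\dots,R_d\}$. So the left powers form a subalgebra. By (T1), it is a Laver table $A_r$, with $R$ corresponding to $1$ and $I$ to $2^r$.

Now take a $(t+1)$-huge embedding with critical sequence $\mu_0<\mu_1<\cdots$, and put $\theta=\mu_{t+1}$. By the closure of the target model, $\theta$ is inaccessible and the restriction of the embedding to $V_\theta$ is a representation. Let $R$ be its trace.

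Put $R^{(0)}=R$ and $R^{(a+1)}=R*R^{(a)}$. We have $(\mu_0,\mu_0)\in R$. By (8.1), $(\mu_a,\mu_a)\in R^{(a)}$ for every $a\le t$. Hence $R^{(t)}\ne I$, which means that $u_t\ne2^r$ in $A_r$. By (T3), $F(t)$ is defined. ∎

Proposition 8.1 is a single theorem of ZFC. So PA verifies that, for each $t$, HUGE proves the $\Sigma^0_1$ sentence "$F(t)$ is defined". If HUGE is 1-consistent, then $F$ is total, and LP follows by [DJ, Theorem 4.4]. This completes the proof of Theorem B. ∎
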